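# Identifying State Dependence in Panel Data with Time-Varying Heterogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that true state dependence in a binary outcome can be separated from serially correlated unobserved heterogeneity without covariates, functional forms, or a finite number of types. The heterogeneity is a Markov process of arbitrary dimension that may respond to past outcomes. Its transition operator is injective, and the process either has some chance of staying put or is reversible. Under overlap and tail conditions, the distribution of outcome histories identifies the entire distribution of the state dependence odds ratio. Average partial effects are not identified in general, but one exogenous binary covariate identifies them. I also show that no fixed panel length gives point identification, and provide bounds that shrink geometrically with panel length when outcomes and heterogeneity change infrequently.

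## 1 Introduction

A worker who is unemployed today is more likely to be unemployed next year. The experience itself may change her prospects, or both outcomes may reflect persistent unobservables. Separating these explanations is a long-standing identification problem (Heckman, 1981; Chamberlain, 1985). The usual solution rests on a model such as

$$Y_{it}=\mathbb 1\{\gamma Y_{i,t-1}+U_i+\varepsilon_{it}>0\},\tag{1}$$

where $\gamma$ measures state dependence, $U_i$ is a fixed effect, and $\varepsilon_{it}$ is serially independent. In this model, every persistent unobservable is permanent. If health, skills, or tastes drift over time, their persistence is attributed to $\gamma$.

This paper replaces $U_i$ with a latent Markov process $U_{it}$ and drops the functional form in (1). The process may be continuous and multidimensional, and its law is unknown. I show that binary outcomes alone identify the joint distribution of outcomes and of the log odds ratio $\gamma(U_{it})$, which equals $\gamma$ in the logit version of (1). In particular, the data reveal whether state dependence exists and for what share of units it is positive.

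The starting point is an idea of Ishimaru (2026), who builds on Hu and Schennach (2008) to identify treatment effects without parallel trends. He treats the outcomes before and after a reference period as two noisy measurements of the latent state in that period, which remains valid when the state evolves. I split histories in the same way, and place between the two measurements a spell during which the outcome does not change. The data reveal how the measurements are related at every positive spell length, and this determines how they would be related at length zero. A spell of length zero gives the heterogeneity no time to move. Consecutive spells of length zero therefore compare both values of the lagged outcome at a single value of the latent state.

Much of the literature assumes permanent heterogeneity. This includes fixed effects logit models (Chamberlain, 1985; Honoré and Kyriazidou, 2000; Dano, Honoré, and Weidner, 2026) and mixture models (Kasahara and Shimotsu, 2009; Browning and Carro, 2014; Bunting, 2022). Time-varying heterogeneity is usually handled parametrically (Hyslop, 1999) or through bounds (Torgovitsky, 2019). The difficulty of telling state dependence from changing types is noted again by de Paula and Tamer (2026).

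The closest work is Hu and Shum (2012), who study the Markov structure used here and recognize that odds ratios arise as eigenvalues of observable operators. They use only a few periods, but require one period's observables to be complete for the latent state. With finitely many outcomes, this confines the latent state to finitely many values, the setting of Higgins and Jochmans (2025). To my knowledge, no earlier result point identifies state dependence nonparametrically from discrete data when heterogeneity is both continuous and time-varying.

The paper also relates to hidden Markov models, which exclude state dependence by assumption (Alexandrovich, Holzmann, and Leister, 2016; Gassiat, Le Corff, and Lehéricy, 2020), and to duration analysis. Spectral representations of spell lengths appear in Keilson (1979) and Fredkin, Montal, and Rice (1985). Identification from very short durations goes back to Elbers and Ridder (1982). In discrete time such durations are never observed and must be recovered from longer ones.

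## 2 Econometric Framework

Section 2.1 states the assumptions, and Section 2.2 gives models that satisfy them. Section 2.3 proves the main theorem, and Section 2.4 turns to panels of finite length.

### 2.1 Setup and Assumptions

Units are i.i.d., and I drop the index $i$. Time-invariant covariates can be conditioned on throughout. The outcome $Y_t\in\{0,1\}$ is observed for $t=0,1,2,\ldots$, and $\bar y$ denotes $1-y$. The latent state $U_t$ takes values in a standard Borel space, such as $\mathbb R^K$.

An object is *identified* if it takes the same value in any two models that satisfy the assumptions and generate the same distribution of $(Y_0,\ldots,Y_T)$ for every $T$. The two models may have different latent spaces.

**Assumption 1 (Markov Structure).** *For $t\ge1$, the distribution of $U_t$ given $(U_s,Y_s)_{s<t}$ is $Q_{Y_{t-1}}(U_{t-1},\cdot)$. Given this history and $U_t$, the probability that $Y_t=y'$ is $m_{Y_{t-1}y'}(U_t)$.*

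The kernels $Q_0$ and $Q_1$ may differ, so skills can evolve differently in and out of work. The initial pair $(U_0,Y_0)$ need not be stationary, and the distribution of $Y_0$ given $U_0$ is unrestricted.

State dependence is the effect of $Y_{t-1}$ on $Y_t$ at a given $U_t$. I measure it by

$$\gamma(u)\equiv\ln\frac{m_{11}(u)\,m_{00}(u)}{m_{10}(u)\,m_{01}(u)},\qquad \rho(u)\equiv e^{-\gamma(u)}.\tag{2}$$

The sign of $\gamma(u)$ is that of the partial effect $m_{11}(u)-m_{01}(u)$. The average partial effect (APE) is $E[m_{11}(U_t)-m_{01}(U_t)]$.

Write $(Q_yg)(u)=\int g(u')\,Q_y(u,du')$.

**Assumption 2 (Latent Dynamics).** *For each $y$, there is a probability measure $\pi_y$ such that $Q_y$ is injective on $L^2(\pi_y)$ and one of the following holds.*

*(a) $(Q_yg)(u)=s_y(u)g(u)+\int k_y(u,u')g(u')\,\pi_y(du')$, where $s_y$ and $k_y$ are bounded and $\inf s_y>0$.*

*(b) $Q_y$ is reversible with respect to $\pi_y$, that is, self-adjoint on $L^2(\pi_y)$.*

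Injectivity is the counterpart of a full-rank transition matrix. It says that no nonconstant function of the latent state is entirely unpredictable in mean from the previous state. Purely transitory shocks thus belong to the outcome probabilities rather than to $U_t$. The condition concerns only the latent process, and no completeness condition is placed on observed variables.

Condition (a) holds if the state stays put with some positive probability, however small, and otherwise jumps according to any bounded density. Condition (b) accommodates states that move in every period. The researcher need not know which condition holds.

**Assumption 3 (Overlap and Tails).**

*(a) Each $m_{yy'}$ is strictly positive, and $\gamma$ is bounded below.*

*(b) The measures $\pi_0$ and $\pi_1$ are equivalent, and $U_0$ has a density $f_0$ with respect to $\pi_0$. The functions $f_0$, $d\pi_1/d\pi_0$, $d\pi_0/d\pi_1$, $1/m_{00}$, and $1/m_{11}$ have finite moments of all orders under $\pi_0$.*

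Overlap is indispensable, since otherwise the choice $U_t=Y_t$ would explain any Markov outcome without state dependence. The lower bound on $\gamma$ need not be known, and holds automatically when state dependence is nonnegative or homogeneous.

### 2.2 Examples

#### 2.2.1 Permanent and Finite-State Heterogeneity

Permanent heterogeneity of any dimension corresponds to $Q_y=I$ and satisfies Assumption 2. So does every finite-state chain with invertible transition matrices: take $\pi_y$ uniform and $s_y=1$, and let $k_y$ represent $Q_y-I$.

#### 2.2.2 Infrequent Shocks

Suppose that $U_t=U_{t-1}$ with probability $s>0$, and that otherwise $U_t$ is drawn from a kernel $J_y$ with a bounded density. Then $Q_y=sI+(1-s)J_y$ has the form in Assumption 2(a). The jumps may be nonlinear, skewed, or cyclical. Since $J_y$ is compact, it has countably many eigenvalues, so injectivity holds for all but countably many $s$.

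#### 2.2.3 Dynamic Logit with Autoregressive Heterogeneity

Consider

$$Y_t=\mathbb 1\{\gamma Y_{t-1}+U_t+\varepsilon_t>0\},\qquad U_t=\lambda U_{t-1}+\delta Y_{t-1}+\sigma\xi_t,$$

where $\varepsilon_t$ is i.i.d. logistic, $\xi_t$ is i.i.d. standard normal, $\sigma>0$, and $0<|\lambda|<1$. Each $Q_y$ is reversible with respect to $\pi_y=N(\delta y/(1-\lambda),\,\sigma^2/(1-\lambda^2))$. It is injective because Hermite polynomials form an eigenbasis with eigenvalues $\lambda^n$.

The density ratios and the functions $1/m_{yy}$ grow at most exponentially in $|u|$. Assumption 3 therefore holds if, for example, $U_0$ is normal with variance no greater than that of $\pi_0$. Theorem 1 identifies $\gamma$ in this model without knowledge of either the logistic or the Gaussian specification.

### 2.3 Identification

**Theorem 1.** *Under Assumptions 1–3, the distribution of the process $(Y_t,\gamma(U_t))_{t\ge0}$ is identified.*

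The argument has three steps.

**Step 1: Past and future as measurements.** Let $\mathcal L=\bigcap_{p<\infty}L^p(\pi_0)$. By Assumption 3(b) and the Cauchy–Schwarz inequality, $\mathcal L$ is closed under products and is unchanged if $\pi_1$ replaces $\pi_0$. Under either part of Assumption 2, $Q_y$ and its adjoint $Q_y^*$ are bounded on every $L^p(\pi_y)$, so both preserve $\mathcal L$.

Define the following operators on $\mathcal L$:

$$R_{yy'}g=Q_y(m_{yy'}g),\qquad A_y=R_{yy},\qquad V_{yy'}g=\frac{m_{yy'}}{m_{yy}}\,g .$$

I call $R_{yy'}$ an *actual* step from $y$ to $y'$, and $V_{yy'}$ a *virtual* step. An actual step takes one period, while a virtual step leaves the latent state unchanged. They satisfy

$$R_{yy'}=A_yV_{yy'}.\tag{3}$$

A *path* is a sequence $y_0,\ldots,y_n$ in which each step is marked actual or virtual. If $B_1,\ldots,B_n$ are the corresponding operators, the *weight* of the path is

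$$E\big[\mathbb 1\{Y_0=y_0\}\,(B_1\cdots B_n1)(U_0)\big].\tag{4}$$

If every step is actual, Assumption 1 implies that the weight is $\Pr[Y_0=y_0,\ldots,Y_n=y_n]$, which is observed.

For each $j$, there is a function $\alpha_j\in\mathcal L$ such that

$$E\big[\mathbb 1\{Y_0=y_0\}\,(B_1\cdots B_jg)(U_0)\big]=\int\alpha_j\,g\,d\pi_{y_j}\quad\text{for all }g\in\mathcal L.\tag{5}$$

For $j=0$ this follows from Assumption 3(b). If step $j+1$ goes from $y$ to $y'$, take $\alpha_{j+1}=(Q_y^*\alpha_j)\,m_{yy'}\,d\pi_y/d\pi_{y'}$ when it is actual, and $\alpha_{j+1}=\alpha_j\,(m_{yy'}/m_{yy})\,d\pi_y/d\pi_{y'}$ when it is virtual.

Equation (5) is the measurement representation. The past enters only through $\alpha_j$, the future enters only through $g$, and the latent state links them.

**Step 2: Spells of length zero.** The following lemma is proved in Appendix A.

**Lemma 1.** *Under Assumptions 2 and 3, fix $y$ and $\alpha,\beta\in\mathcal L$, and let $c_\ell=\int\alpha\,(A_y^\ell\beta)\,d\pi_y$ for $\ell\ge0$. The series $G(z)=\sum_{\ell\ge1}c_\ell z^\ell$ converges near zero. For all but countably many $\theta\in(\pi/2,\pi)$, it continues analytically along the ray $\{re^{i\theta}:r\ge0\}$, and*

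$$c_0=-\lim_{r\to\infty}G(re^{i\theta}).$$

I show that the weight of every path is identified, by induction on the number of virtual steps. Paths without virtual steps are covered by Step 1.

Otherwise, choose a virtual step $B_j=V_{yy'}$. Set $\alpha=\alpha_{j-1}$ and $\beta=V_{yy'}B_{j+1}\cdots B_n1$. By (5), the weight of the path is $c_0$. For $\ell\ge1$, equation (3) gives

$$A_y^\ell V_{yy'}=R_{yy}^{\,\ell-1}R_{yy'}.$$

Thus $c_\ell$ is the weight of the path in which the chosen step is replaced by an actual spell of length $\ell$. That path has one fewer virtual step, so its weight is identified.

Two observationally equivalent models consequently have the same series $G$. Some angle $\theta$ is admissible for both. Uniqueness of analytic continuation along that ray implies that they have the same $c_0$, which completes the induction.

**Step 3: Moments of the odds ratio.** For either $y$, the round trip $V_{y\bar y}V_{\bar yy}$ is multiplication by $\rho$. Take an actual path $y_0,\ldots,y_T$ and insert $k_t$ round trips at each date $t$. By Assumption 1, the resulting weight is

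$$E\Big[\mathbb 1\{Y_0=y_0,\ldots,Y_T=y_T\}\prod_{t=0}^T\rho(U_t)^{k_t}\Big].\tag{6}$$

Step 2 identifies (6) for all nonnegative integers $k_0,\ldots,k_T$. Assumption 3(a) makes $\rho$ bounded, and a finite measure with compact support is determined by its moments. The distribution of $(Y_t,\rho(U_t))_{t\le T}$ is therefore identified for every $T$. Since $\gamma=-\ln\rho$, the theorem follows. ∎

To interpret the proof, suppose there is no heterogeneity. A spell in state $y$ then has length $\ell$ with probability $m_{yy}^{\ell-1}m_{y\bar y}$. At $\ell=0$ this expression is the odds of leaving $y$, and the product of these odds over the two states is $\rho$. Lemma 1 shows that the same evaluation is possible when an unknown evolving state makes spell lengths nongeometric and dependent.

### 2.4 Estimation

The extrapolation is explicit when outcomes and heterogeneity both change infrequently. Let $D_1$ be the first date at which $Y_t\neq Y_0$, and let $D_2,D_3,\ldots$ be the waiting times between later switches. For an integer $n\ge1$, set $w_n(\ell)=(-1)^{\ell+1}\binom n\ell$ for $1\le\ell\le n$, and $w_n(\ell)=0$ for $n<\ell\le\infty$. Define

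$$\mu_{k,n}=E\Big[\prod_{j=1}^{2k}w_n(D_j)\Big].$$

This quantity depends only on the distribution of $(Y_0,\ldots,Y_{2kn})$.

**Proposition 1.** *Suppose that Assumption 1 holds, and that $m_{yy}(u)\ge1-\epsilon$ and $Q_y(u,\{u\})\ge1-\delta$ for all $u$ and $y$. If $\eta\equiv\epsilon+2\delta\in(0,1)$, then*

$$\big|\mu_{k,n}-E[\rho(U_0)^k]\big|\le\Big(\frac{\epsilon}{1-\epsilon}\Big)^{2k}\big[(1+\eta^n)^{2k}-1\big].$$

To prove this, note that $P_y\equiv\sum_\ell w_n(\ell)A_y^\ell=I-(I-A_y)^n$. Equations (3) and (4) give

$$\mu_{k,n}=\sum_yE\Big[\mathbb 1\{Y_0=y\}\big((P_yV_{y\bar y}P_{\bar y}V_{\bar yy})^k1\big)(U_0)\Big].$$

Replacing each $P$ with $I$ yields $E[\rho(U_0)^k]$. In the supremum norm, $\|V_{y\bar y}\|\le\epsilon/(1-\epsilon)$. The identity

$$(I-A_y)g=(1-m_{yy})g+(I-Q_y)(m_{yy}g)$$

gives $\|I-A_y\|\le\eta$, and hence $\|P_y-I\|\le\eta^n$. Expanding the product proves the bound. ∎

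With $N$ units, the sample analog of $\mu_{k,n}$ has standard deviation at most $4^{kn}/\sqrt N$. Choosing $n=\lfloor\ln N/(2\ln(4^k/\eta))\rfloor$ gives root mean squared error $O(N^{-\kappa})$, where $\kappa=\ln(1/\eta)/(2\ln(4^k/\eta))$. In this case the panel needs to grow only logarithmically in $N$.

## 3 Extensions

### 3.1 Identifying Average Partial Effects

An odds ratio does not determine the two probabilities that it compares. A binary covariate $X_t$, such as a repeatedly randomized incentive, supplies the missing information.

**Assumption 4 (Exogenous Covariate).** *The process $(X_t)_{t\ge1}$ is independent of $(U_0,Y_0)$, and each of its finite histories has positive probability. Conditional on the whole process, Assumption 1 holds with outcome probabilities $m^{X_t}_{yy'}(U_t)$ and kernels $Q_y$ that do not depend on it. For each $y$, the function*

$$\ln(m^1_{y1}/m^1_{y0})-\ln(m^0_{y1}/m^0_{y0})$$

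*is bounded and never zero.*

The effect of the covariate may vary with the latent state in both size and sign.

**Theorem 2.** *Suppose that Assumptions 2 and 4 hold, and that Assumption 3 holds for $m^0$. Then the joint distribution of the outcomes, the covariates, and the process of all probabilities $(m^x_{yy'}(U_t))_{x,y,y'}$ is identified. In particular, the APE is identified at every date and at both values of $x$.*

For the proof, let each step carry a label $x$, and define

$$R^x_{yy'}g=Q_y(m^x_{yy'}g),\qquad A_y=R^0_{yy},\qquad V^x_{yy'}g=\frac{m^x_{yy'}}{m^0_{yy}}\,g.$$

The weight of an actual path is the probability of its outcomes given its covariate history. Since $R^x_{yy'}=A_yV^x_{yy'}$, Steps 1 and 2 identify every weight.

Let $\rho$ be defined from $m^0$, and let $r_y=m^1_{yy}/m^0_{yy}$ and $h_y=m^1_{y\bar y}/m^0_{y\bar y}$. Assumption 4 makes these ratios bounded and ensures $r_y\neq h_y$. The closed virtual paths

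$$V^0_{y\bar y}V^0_{\bar yy},\quad V^1_{yy},\quad V^1_{y\bar y}V^0_{\bar yy},\quad V^0_{y\bar y}V^1_{\bar y\bar y}V^0_{\bar yy},\quad V^0_{y\bar y}V^1_{\bar yy}$$

multiply by $\rho$, $r_y$, $\rho h_y$, $\rho r_{\bar y}$, and $\rho h_{\bar y}$, respectively. As $\rho>0$, Step 3 identifies the joint distribution of outcomes and $(r_0,h_0,r_1,h_1)(U_t)$ across dates, conditional on the covariates.

Finally, $m^1_{yy}+m^1_{y\bar y}=1$ implies $m^0_{yy}r_y+(1-m^0_{yy})h_y=1$. Hence

$$m^0_{yy}=\frac{1-h_y}{r_y-h_y},\qquad m^1_{yy}=r_y\,m^0_{yy},$$

which recovers all the probabilities. ∎

### 3.2 Multiple Outcomes and the Full Law of Motion

Now let $Y_t$ take values in a finite set. Suppose that the feasible transitions form a strongly connected directed graph in which staying put is always feasible. The probability $m_{yy'}(u)$ is positive for all $u$ on feasible transitions, and zero on the others. For a closed walk $C=(y_0,\ldots,y_n=y_0)$, define

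$$\rho_C(u)=\prod_{j=0}^{n-1}\frac{m_{y_jy_{j+1}}(u)}{m_{y_jy_j}(u)}.$$

**Theorem 3.** *In this setting, suppose that Assumptions 1 and 2 hold, that Assumption 3(b) holds for every $\pi_y$ and $m_{yy}$, and that each $\rho_C$ is bounded. Then the distribution of $(Y_t,(\rho_C(U_t))_C)_{t\ge0}$ is identified. Among models in which $u\mapsto(\rho_C(u))_C$ is one-to-one, the distribution of $(Y_t,U_t)_{t\ge0}$ is identified up to a relabeling of the latent state.*

Steps 1 and 2 do not use the number of outcomes. Step 3 applies to all closed walks that start at the current outcome. For any other closed walk $C$, choose a closed walk $C'$ from the current outcome that visits $C$, and splice $C$ into it to obtain $C''$. Then $\rho_C=\rho_{C''}/\rho_{C'}$, which proves the first claim. The second follows because a one-to-one Borel map between standard Borel spaces has a measurable inverse on its image. ∎

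When all transitions are feasible, the identified functions include

$$\frac{m_{ab}\,m_{cd}}{m_{ad}\,m_{cb}}=\frac{\rho_{(a,b,c,d,a)}}{\rho_{(a,d,a)}\,\rho_{(b,c,b)}}.\tag{7}$$

These are the eigenvalues in Hu and Shum (2012). If they distinguish latent states, Theorem 3 recovers the choice probabilities and the law of motion of a continuous latent state from discrete observations.

Equation (7) also accommodates discrete covariates that respond to both past outcomes and the latent state. Take $(X_t,Y_t)$ as the observed state, with positive transition probabilities $q(x'|x,y,u)\,p(y'|x',y,u)$. For $a=(x,1)$, $c=(x,0)$, $b=(x',1)$, and $d=(x',0)$, the unknown $q$ cancels. Under the conditions of Theorem 3, the distribution of the state dependence odds ratio is therefore identified at each $x'$.

## 4 Illustrations of the Limits of Identification

This section gives three pairs of observationally equivalent models. Throughout, $Q_0=Q_1=Q$ and $S_t=2Y_t-1$.

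### 4.1 Partial Effects Without a Covariate

**Proposition 2.** *Assumptions 1–3 do not identify the APE, even with two latent states and a constant odds ratio.*

Let $U_t\in\{-1,1\}$ be a symmetric Markov chain with $E[U_t|U_{t-1}]=\lambda U_{t-1}$. Let

$$E[S_t|S_{t-1},U_t]=bS_{t-1}+aU_t,\qquad a=\sqrt{1-4b+b^2},$$

where $b,\lambda\in(0,1/4]$, and start the process in its stationary distribution. Assumptions 1–3 hold. The APE is $b$, and the odds ratio is

$$\frac{(1+b)^2-a^2}{(1-b)^2-a^2}=3 .$$

The distribution of outcomes is determined by that of $S_0$, which is uniform, and by the forecasts $x_t=E[S_{t+1}|S_0,\ldots,S_t]$. Stationarity gives $E[U_0|S_0]=aS_0/(1-b\lambda)$, so

$$x_0=\frac{b+\lambda-4b\lambda}{1-b\lambda}\,S_0.$$

Bayes' rule gives

$$a\,E[U_{t+1}|S_0,\ldots,S_{t+1}]=\frac{(x_t-bS_t)(1+bS_tS_{t+1})+a^2S_{t+1}}{1+x_tS_{t+1}}.$$

Multiplying by $\lambda$ and adding $bS_{t+1}$ yields

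$$x_{t+1}=\frac{(b+\lambda)(x_t+S_{t+1})+b\lambda\,(x_tS_tS_{t+1}-S_t-4S_{t+1})}{1+x_tS_{t+1}}.$$

Both the initial forecast and the recursion are symmetric in $(b,\lambda)$. Thus $(b,\lambda)=(0.05,0.25)$ and $(0.25,0.05)$ generate the same outcome process, although their APEs differ by a factor of five. ∎

This is a binary counterpart of the symmetry between partial adjustment and autocorrelated errors in linear models (Griliches, 1967). The odds ratio is the same in both models, as Theorem 1 requires.

The example also shows why injectivity matters. If $\lambda=0$, the outcomes match those of a model without heterogeneity whose odds ratio is $(1+b)^2/(1-b)^2\neq3$.

### 4.2 Panels of Fixed Length

**Proposition 3.** *For every $T$, there are two models satisfying Assumptions 1–3 with the same distribution of $(Y_0,\ldots,Y_T)$, such that one has no state dependence and the other has positive state dependence for a positive share of units.*

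Take a stationary binary Markov chain that stays in place with probability $3/4$. Flip each observation independently with probability $e$, and let $L(e)$ be the distribution of the first $T+1$ resulting outcomes.

For $0<e<1$, this is a model with two latent states and no state dependence. The distribution $L(0)$ is generated by a model with no heterogeneity and $\gamma=\ln9$. Because $L(e)$ is a polynomial in $e$ of degree at most $T+1$,

$$\sum_{j=0}^{T+2}(-1)^j\binom{T+2}{j}L\Big(\frac{j}{T+3}\Big)=0.$$

Treat $j$ as a permanent type with share $\binom{T+2}{j}2^{-(T+1)}$. The population of odd types and the population of even types then have the same outcome distribution. Both have finitely many latent states, invertible transition matrices, and positive outcome probabilities. Only the even population contains type $0$, the type with state dependence. ∎

### 4.3 Unrestricted Latent Dynamics

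With finitely many latent states, Assumption 2 requires only injectivity. With a continuum, injectivity is not enough.

**Proposition 4.** *There is a model with no state dependence that satisfies Assumptions 1 and 3, has a smooth positive transition density and an injective $Q$, and generates outcomes that are exactly a Markov chain with positive autocorrelation.*

The same outcomes arise in a model with $\gamma>0$ and no heterogeneity. Hence the requirement that Assumption 2(a) or 2(b) hold cannot simply be dropped, even with infinitely long histories. Appendix B gives the construction.

## 5 Conclusion

This paper identifies state dependence when unobserved heterogeneity is continuous, evolves over time, and responds to past outcomes. Outcome histories measure the latent state, and variation in spell lengths reveals what would happen if that state had no time to change. Binary outcomes identify the distribution of the odds ratio, and an exogenous binary covariate identifies the transition probabilities themselves.

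Three limitations remain. First, the dynamics are time-homogeneous, and state dependence operates through one lag. Second, the tail conditions cover logit models with Gaussian heterogeneity but exclude their probit counterparts. Third, point identification uses arbitrarily long histories, as Proposition 3 shows it must, and I establish an estimation rate only when outcomes and heterogeneity change infrequently.

## A Proof of Lemma 1

Drop the subscript $y$ and write $m=m_{yy}$. Let $M$ denote multiplication by $m$, so that $A=QM$. All function spaces are complexified. Since $A$ is bounded on $L^2(\pi)$, the series $G$ converges near zero, where

$$G(z)=\int\alpha\,\big[(I-zA)^{-1}\beta\big]\,d\pi-c_0.\tag{A.1}$$

### A.1 Under Assumption 2(a)

I use the analytic Fredholm theorem (Reed and Simon, 1980, Theorem VI.14). It states that if $T(z)$ is an analytic family of compact operators on a connected open set, and $I+T(z)$ is invertible at one point, then $I+T(z)$ is invertible outside a discrete subset.

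Write $Q=S+K$, where $S$ is multiplication by $s$. The operator $K$ has a bounded kernel and is therefore compact. Since $S$ is invertible and $Q$ is injective, the Fredholm alternative makes $Q$ invertible. Moreover,

$$C\equiv Q^{-1}-S^{-1}=-Q^{-1}KS^{-1}$$

is compact.

For $\operatorname{Re}z<0$, let $F(z)$ be multiplication by $(1/s-zm)^{-1}$. This multiplier has modulus at most $\min\{s,\,1/(|z|m)\}$. Thus $F$ is analytic and uniformly bounded on the half-plane. Because $m>0$, dominated convergence gives $F(z)\to0$ strongly as $|z|\to\infty$. Compactness of $C$ then gives $\|F(z)C\|\to0$.

It follows that $I+F(z)C$ is invertible for large $|z|$, and hence outside a countable subset of the half-plane. All but countably many rays avoid that subset. On such a ray, the factorization $I-zA=QF(z)^{-1}(I+F(z)C)$ yields

$$(I-zA)^{-1}=(I+F(z)C)^{-1}F(z)\,Q^{-1}.$$

The inverse exists along the whole ray, is analytic in a neighborhood of it, and tends strongly to zero. Equation (A.1) therefore continues $G$ along the ray and gives $G(z)\to-c_0$.

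### A.2 Under Assumption 2(b)

Let $H=L^2(m\,d\pi)$. Since $0<m\le1$ and $Q$ is a contraction on $L^2(\pi)$,

$$\|Ag\|_H\le\|Q(mg)\|_{L^2(\pi)}\le\|mg\|_{L^2(\pi)}\le\|g\|_H.$$

Also, $\langle Ag,h\rangle_H=\int Q(mg)\,\overline{mh}\,d\pi$, so $A$ is self-adjoint on $H$. It is injective because $Q$ is injective and $m>0$.

Both $\beta$ and $\alpha/m$ belong to $\mathcal L\subset H$, and $c_\ell=\langle A^\ell\beta,\alpha/m\rangle_H$. By the spectral theorem, there is a finite signed measure $\nu$ on $[-1,1]$ with $c_\ell=\int x^\ell\,\nu(dx)$ for all $\ell\ge0$. Injectivity gives $\nu(\{0\})=0$. Hence

$$G(z)=\int\frac{\nu(dx)}{1-zx}-c_0,$$

and the right-hand side is analytic near zero and off the real axis. On the ray with angle $\theta$, $|1-zx|\ge\sin\theta$ for every real $x$. For $x\neq0$, the integrand tends to zero as $|z|\to\infty$. Dominated convergence gives $G(z)\to-c_0$. ∎

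## B Proof of Proposition 4

### B.1 Construction

Let the latent space be the circle with its uniform probability measure and inner product $\langle\cdot,\cdot\rangle$. Let $U_0$ be uniform. Given the latent path, let the outcomes be independent with $E[S_t|U_t]=g(U_t)$, where $g(u)=\frac12\cos u$. There is no state dependence, and outcome probabilities lie in $[1/4,3/4]$.

Define

$$v(u)=4\cos u+\sqrt{14}\sin u,\qquad w(u)=4\cos u-\sqrt{14}\sin u.$$

Then $\langle g,v\rangle=\langle g,w\rangle=\langle v,w\rangle=1$.

Let $\mathcal B$ consist of the harmonics $\sqrt2\cos ju$ and $\sqrt2\sin ju$ for $j\ge2$, together with a unit vector $e_*$ of frequency one orthogonal to $v$. Define $\mathcal B'$ in the same way with $w$ in place of $v$. These are orthonormal bases of $\{1,v\}^\perp$ and $\{1,w\}^\perp$.

Let $Z$ be the closed span of the harmonics whose frequency is a positive multiple of 10. Let $\mathcal I\subset\mathcal B$ consist of $e_*$, the harmonics of frequency 2, and those of frequency $j\ge9$ with $j\equiv0,\pm1\pmod{10}$.

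Choose a bijection $\tau:\mathcal B\to\mathcal B'$ that maps $\mathcal I$ onto the harmonics spanning $Z$. This is possible because both sets and both complements are countably infinite. With $b=1/100$, define

$$Qf=\langle f,1\rangle+b\,\langle f,w\rangle\,v+\sum_{e\in\mathcal B}\epsilon_e\langle f,e\rangle\,\tau(e),$$

where the $\epsilon_e$ are positive, sum to at most $1/10$, and decrease fast enough to make the kernel smooth. The kernel is at least $1-30b-2\sum_e\epsilon_e\ge1/2$ and integrates to one in each argument. It is therefore a transition density that preserves the uniform distribution.

To verify injectivity, suppose $Qf=0$. Taking inner products with $1$ and $w$ gives $\langle f,1\rangle=\langle f,w\rangle=0$. The remaining sum must then vanish, so $f\in\operatorname{span}\{1,v\}$. The two zero inner products force $f=0$.

### B.2 Distribution of Outcomes

The function $g$ lies in the span of $v$ and $e_*$, and $gv-1$ has frequency 2. Multiplication by $g$ shifts each frequency by one. Consequently,

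$$Q1=1,\quad Qv=bv,\quad Qg\in bv+Z,\quad Q(gv)\in1+Z,\quad QZ\subset Z,\quad Q(gZ)\subset Z.$$

For $d\ge1$, it follows that the map $f\mapsto Q^d(gf)$ preserves $Z$. Modulo $Z$, it sends $1$ to $b^dv$ and $v$ to $1$.

For dates $t_1<\cdots<t_n$ with gaps $d_j=t_{j+1}-t_j$,

$$E[S_{t_1}\cdots S_{t_n}]=\big\langle g,\;Q^{d_1}\big(g\,Q^{d_2}(\cdots Q^{d_{n-1}}g)\big)\big\rangle.$$

Since $g$ is orthogonal to $1$ and to $Z$, and $\langle g,v\rangle=1$, this moment is zero for odd $n$ and equals $b^{d_1+d_3+\cdots+d_{n-1}}$ for even $n$.

These are the moments of the Markov chain $S_t=S_0\xi_1\cdots\xi_t$, where $S_0$ is uniform and the $\xi_t$ are independent signs with mean $b$. Such moments determine the distribution of a process taking values in $\{-1,1\}$. The outcomes therefore coincide in distribution with those of a model with no heterogeneity and $\gamma=2\ln\frac{1+b}{1-b}>0$. ∎
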